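\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\su}{\sqrt{u}}
\newcommand{\suj}{\sqrt{u_j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem*{notations}{Notations}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\begin{document}

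\title{Poisson Eigenvalue Statistics and Simplicity of the Singular Spectrum\\ for Continuum Anderson Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the local eigenvalue statistics of the Anderson model on $\R^d$, in any dimension. We prove that they are Poisson at almost every energy of the localized regime, and that the limits at almost every tuple of energies are independent. For $d\geq 2$, the Poisson law was previously known only in an interval at the bottom of the spectrum. The proof needs no Minami estimate. It adapts a method from quantitative recurrence, in which the limit is recognized as the only fixed point of an exact relation between a hitting law and a return law. To exclude clusters, we show that the Birman--Schwinger operator of one site has simple nonzero eigenvalues at almost every energy. It follows that the singular spectrum of the model is almost surely simple, with no assumption of localization.
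\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We consider the continuum Anderson model
\begin{equation}\label{eq:model}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{j\in\Z^d}\omega_j\,u(x-j),
\end{equation}
on $L^2(\R^d)$, where $u\geq0$ has compact support and the couplings $\omega_j$ are bounded random variables. Let $\lambda_1^L\leq\lambda_2^L\leq\cdots$ be the eigenvalues of its restriction to a cube of side $L$. Their mean spacing is of order $L^{-d}$, and our object is the limit of the point process
\[
\xi_L^E:=\sum_{k\geq1}\delta_{L^d(\lambda_k^L-E)} .
\]
It has long been expected that this limit is a Poisson process when the energy $E$ lies in the localized part of the spectrum.

Molchanov \cite{Mol81} proved such a theorem for a model on the line, and Minami \cite{Min96} for the Anderson model on $\Z^d$. On the lattice, Germinet and Klopp \cite{GKl14} went on to obtain the level spacing distribution. Klopp \cite{Klo11} proved there that the limits at two energies are independent if $d=1$ or if the energies are far apart. He also treated a large class of continuum models on the line \cite{Klo14}. In higher dimensions, these results rest on Minami's bound for the probability of finding two eigenvalues in a short interval. The proof of that bound uses the fact that each coupling multiplies an operator of rank one.

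In \eqref{eq:model} the rank is infinite. A Minami estimate for this case was proposed in \cite{CGK10}, but its proof has a gap (see the erratum). Hislop and Krishna \cite{HK15} showed that the limit points in the localized regime are compound Poisson, which leaves clusters possible. The strongest result known to us is that of Dietlein and Elgart \cite{DE21}. They prove Poisson statistics and simplicity of the eigenvalues in an explicit interval at the bottom of the spectrum, for independent couplings with a regular density, when the translates of $u$ cover $\R^d$. Their way of splitting close eigenvalues requires low energy. It does not reach the rest of the localized regime, for instance higher band edges or the long intervals that are localized at large disorder.

We remove the restriction on the energy. The results are described loosely here, and exact statements are given in Section \ref{sec:results}. The couplings may form any stationary ergodic field in which one coupling has a bounded density given all the others. No covering condition is imposed.

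\medskip
\noindent\textbf{Theorem A.} \textit{Let $d\geq1$. For almost every energy $E$ in the localized regime of \eqref{eq:model}, $\xi_L^E$ converges in law to the Poisson process whose intensity is the density of states at $E$. For almost every tuple of such energies, the convergence is joint and the limits are independent.}
\medskip

This is Theorem \ref{thm:poisson}. The level spacing distribution of a typical sample follows (Corollary \ref{cor:spacing}).

The method comes from the study of rare events in ergodic theory, in the form given by Bansard-Tresse \cite{BT24}, who builds on \cite{HLV05,Zwe16,RZ20}; see also \cite{Zwe22}. There, the visits to a small set are observed either from a typical point (the hitting process) or from a point of the set (the return process). The two laws are tied by an equation with a unique fixed point, so it is enough to show that they agree in the limit. This needs no rate of mixing. After a negligible delay, conditioning on the set leaves only a density from a compact subset of $L^1$, and ergodic averaging removes that density.

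In \cite{BT24} the invariant measure is infinite, the equation comes from a decomposition at the last visit, and the fixed point is the fractional Poisson process. Our intensity is finite, so the fixed point is the ordinary Poisson law. We obtain the equation by a change of variables, and the role of the delay is played by forgetting a single coupling.

\medskip
\noindent\textbf{Theorem B} (Abstract result). \textit{The law of the number of eigenvalues in a set of energies is tied by an exact equation to a return law, obtained by tuning one coupling so as to create an eigenvalue in that set. The only fixed point of the equation is the Poisson law. If the resolvent seen from one site has an infinite volume limit at $E$, and the tuned values of the coupling are non-degenerate, then the two laws agree in the limit.}
\medskip

See Theorems \ref{thm:relation} and \ref{thm:sufficient}. The fixed point equation for the counts is the classical one of Chen \cite{Che75}, and the density that appears is a conditional intensity in the spirit of Papangelou \cite{Pap74}. Exchanging a coupling for the energy is a familiar step in spectral averaging \cite{SW86,AENSS06}.

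In dynamics, clusters of visits are caused by periodic points. Here they would be caused by a value of one coupling that creates two eigenvalues at once, so we are led to the multiplicity of the spectrum. On the lattice, Simon \cite{Sim94} proved that the eigenvalues are simple, and Jak\v{s}i\'c and Last \cite{JL06} that the whole singular spectrum is. Both proofs are rank one arguments. With the continuum problem in view, Naboko, Nichols and Stolz \cite{NNS13} treated some lattice models of finite rank. We obtain the continuum statement at all energies (Theorem \ref{thm:simple}).

\medskip
\noindent\textbf{Theorem C.} \textit{For every $d\geq1$, the singular spectrum of \eqref{eq:model} is almost surely simple. In particular, almost surely all eigenvalues are simple.}
\medskip

From \cite{NNS13} we take the plan of proving that a Birman--Schwinger operator has simple spectrum far from the spectrum of $H_\omega$, and then continuing analytically in the energy. Infinite rank calls for two further arguments. Below the spectrum, we split multiple eigenvalues by using distant couplings and the far field of the eigenfunctions. We then use a subharmonic function to show that a multiple eigenvalue cannot be lost at $0$ during the continuation.

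Section \ref{sec:results} contains the statements. The abstract results are proved in Section \ref{sec:abstract}, and Theorems A and C in Section \ref{sec:anderson}. Section \ref{sec:perspective} adds a periodic background and lists what is left open. Two short proofs are deferred to the appendix.

\section{Statement of results}\label{sec:results}

\subsection{Preliminaries}

Write $u_j:=u(\cdot-j)$, $U:=\sum_ju_j$ and $(T^j\omega)_i:=\omega_{i+j}$. Two hypotheses are in force throughout.
\begin{itemize}
\item[(H1)] The function $u$ is measurable, bounded, non-negative and compactly supported. It is bounded below by a positive constant on some ball.
\item[(H2)] The law $\PP$ of $\omega\in[-M,M]^{\Z^d}$ is invariant and ergodic under $(T^j)_{j\in\Z^d}$. Given $(\omega_j)_{j\neq0}$, the coupling $\omega_0$ has a density $t\mapsto\rho(t,\omega)$, bounded by a constant $\rho_+$.
\end{itemize}
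We take $\rho$ jointly measurable, independent of $\omega_0$, and zero for $|t|>M$. Independent, identically distributed couplings with a bounded, compactly supported density satisfy (H2).

For $L\in\N$ let $\Lambda_L:=(-L/2,L/2)^d$. A \emph{box} of side $L$ is a translate of $\Lambda_L$ by a vector of $\Z^d$. We fix Dirichlet, Neumann or periodic boundary conditions and write $H_\omega^\Lambda$ for the restriction of $H_\omega$ to a box $\Lambda$. Functions on $\Lambda$ are extended by zero. The process $\xi_L^E$ is built from $H_\omega^{\Lambda_L}$. The density of states measure $\nu$ is the vague limit of $L^{-d}\,\EE\tr\one_{(\cdot)}(H_\omega^{\Lambda_L})$, see \cite{PF92}. By Corollary \ref{cor:wegner} below, it has a locally bounded density $n$.

For $z$ in the relevant resolvent set, we define the compact operators
\[
\Gamma^\Lambda(z):=(H_\omega^\Lambda-z)^{-1}\su,\qquad K^\Lambda(z):=\su\,\Gamma^\Lambda(z),\qquad K_\omega(z):=\su\,(H_\omega-z)^{-1}\su .
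\]
The last two are the Birman--Schwinger operators of the site $0$.

\begin{defn}[Localization interval]\label{def:loc}
A bounded open interval $J$ is a localization interval if there are integers $\ell_1<\ell_2<\cdots$ with $\ell_{k+1}\leq\ell_k^2$ such that, for every $p>0$ and all $k\geq k_0(p)$,
\[
\sup_{E\in J}\PP\Big(\big\|\one_{\Lambda_{\ell_k-1}\setminus\Lambda_{\ell_k-3}}\Gamma^{\Lambda_{\ell_k}}(E)\big\|>\ell_k^{-p}\Big)\leq\ell_k^{-p}.
\]
The \emph{localized regime} $\Sigma_{\mathrm{loc}}$ is the union of all localization intervals.
\end{defn}

\begin{rem}
This is a weak form of the conclusion of multiscale analysis. For i.i.d.\ couplings, $\Sigma_{\mathrm{loc}}$ contains every energy at which that analysis can be started \cite{GK01}. These energies form the region of complete localization, which is also the region of strong dynamical localization \cite{GK04}. By Markov's inequality, the finite volume fractional moment bounds of \cite{AENSS06} also imply the condition.
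\end{rem}

We shall use the following known facts.
\begin{itemize}
\item[(F1)] If $\psi\in H^2_{\mathrm{loc}}$ satisfies $|\Delta\psi|\leq C|\psi|$ on a connected open set and vanishes on a ball, then $\psi=0$ \cite[Section XIII.13]{RS78}.
\item[(F2)] Given $u$, $E_+$ and $C$, there is $c>0$ with the following property. For every box, every potential bounded by $C$, and every eigenfunction $\varphi$ with eigenvalue at most $E_+$, we have $\langle\varphi,U\varphi\rangle\geq c\|\varphi\|^2$. This is a case of the scale-free unique continuation principle \cite{NTTV18}.
\item[(F3)] In a real analytic family of self-adjoint operators, the eigenvalues issued from an isolated eigenvalue of finite multiplicity can locally be labelled as analytic functions, with analytic orthonormal eigenvectors. For $t\mapsto H^\Lambda_\omega+tu_j$, this can be done for all eigenvalues and all $t\in\R$ at once \cite[Section VII.3]{Kat76}.
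\item[(F4)] If $H$ is self-adjoint and $X$ is Hilbert--Schmidt, then $X(H-z)^{-1}X^*$ has nontangential limits in norm, from the upper half-plane, at almost every real point \cite{BE67,Nab90}.
\item[(F5)] If $Z\subset\R$ is a Borel set of measure zero, then $\su\,\one_Z(H_\omega+\tau u)=0$ for almost every $\tau\in\R$ \cite{CH94}.
\end{itemize}

\begin{notations}
The configuration obtained from $\omega$ by setting $\omega_j=t$ is written $\omega^{j,t}$. Lebesgue measure is written $|\cdot|$, and ``almost every'' refers to it, while ``almost surely'' refers to $\PP$. Multiplicities of eigenvalues of non self-adjoint operators are algebraic.
\end{notations}

If $\varphi,\varphi'$ are eigenfunctions for the configurations $\omega^{j,t},\omega^{j,t'}$, with eigenvalues $E,E'$, both in the same box or both in $\R^d$, then self-adjointness gives
\begin{equation}\label{eq:two}
(E-E')\langle\varphi,\varphi'\rangle=(t-t')\langle\varphi,u_j\varphi'\rangle .
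\end{equation}

\subsection{Abstract results}

\subsubsection{The relation between the hitting law and the return law}

Fix an energy $E_+$. We share each eigenvalue among the sites, in such a way that a site only sees finitely many components of the eigenfunction.

\begin{lem}\label{lem:Q}
There are $\kappa>0$ and an orthogonal projection $Q$ of finite rank on $L^2(\R^d)$ with the following property. Let $Q_j$ be the translate of $Q$ by $j$, and let $B:=\sum_j\suj\,Q_j\suj$, so that $0\leq B\leq U$. Then $\langle\varphi,B\varphi\rangle\geq\kappa\|\varphi\|^2$ for every box $\Lambda$, every $\omega$ with $\sup_j|\omega_j|\leq M+1$, and every eigenfunction $\varphi$ of $H^\Lambda_\omega$ with eigenvalue at most $E_+$.
\end{lem}

\begin{defn}[Resonances and their weights]
Fix a box $\Lambda$. A real number $t$ is a resonance of the site $j$ at energy $E$ if $E$ is an eigenvalue of $H^\Lambda_{\omega^{j,t}}$. Let $P$ be the eigenprojection, and $\Pi$ the orthogonal projection onto $\suj\Ran P$. For $|t|\leq M+1$ and $E\leq E_+$, the weight of the resonance is
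\[
w_j(t,E):=\frac{\tr P}{\tr BP}\,\tr(Q_j\Pi).
\]
Sums over $t$ run over the resonances in $[-M,M]$.
\end{defn}

\begin{thm}\label{thm:relation}
For $E\leq E_+$ we have $\sum_tw_j(t,E)\leq\kappa^{-1}\rank Q$. Moreover, let $I\subset(-\infty,E_+]$ be a Borel set and $N(\omega):=\tr\one_I(H^\Lambda_\omega)$. For every bounded function $g$ on the integers,
\begin{equation}\label{eq:relation}
\EE[Ng(N)]=\sum_{j\in\Z^d}\int_I\EE\Big[\sum_t\rho(t,T^j\omega)\,w_j(t,E)\,g\big(N(\omega^{j,t})\big)\Big]\dd E .
\end{equation}
\end{thm}

Only $O(L^d)$ sites contribute when $\Lambda$ has side $L$. The case $g=1$ therefore gives back the Wegner estimate (compare \cite{CHK07}).

\begin{cor}\label{cor:wegner}
We have $\EE N\leq CL^d|I|$. In particular, for $E\leq E_+-1$ and $y\geq1$,
\[
\PP\big(\|(H^\Lambda_\omega-E)^{-1}\|\geq y\big)\leq CL^d/y .
\]
\end{cor}

We call $p(k):=\PP(N=k)$ the \emph{hitting law}. When $\EE N>0$, the \emph{return law} $\widetilde p(k)$ is the right side of \eqref{eq:relation} with $g=\one_{\{k+1\}}$, divided by $\EE N$. It is the law of the number of further eigenvalues in $I$, once a coupling has been tuned to put one there. With these names, \eqref{eq:relation} reads
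\begin{equation}\label{eq:fixed}
(k+1)\,p(k+1)=\EE N\cdot\widetilde p(k),\qquad k\geq0 .
\end{equation}

\subsubsection{The Poisson law as a common limit}

For a given mean, the Poisson law is the only solution of \eqref{eq:fixed} with $\widetilde p=p$. We use this in the following form.

\begin{prop}\label{prop:fixed}
Let $N_L$ be non-negative integer valued random variables with $\EE N_L\to m<\infty$. Suppose that $(k+1)\PP(N_L=k+1)-m\,\PP(N_L=k)\to0$ for every $k\geq0$. Then $N_L$ converges in law to the Poisson law of mean $m$.
\end{prop}

A sequence of boxes $\Lambda=\Lambda(L)$ of side $L\to\infty$ is \emph{admissible} if $\Lambda(L)$ contains the ball of radius $\sqrt L$ centred at the origin.

\medskip
\noindent\textbf{Assumptions (A).} Distinct energies $E_1,\dots,E_r<E_+-1$ satisfy (A) if (A1)--(A3) hold for each $E\in\{E_1,\dots,E_r\}$, and (A4) holds.
\begin{itemize}
\item[(A1)] There is a random compact operator $\Gamma(E)$ such that, along every admissible sequence and for every $\alpha\in\R$,
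\[
\|\Gamma^\Lambda(E+\alpha L^{-d})-\Gamma(E)\|\to0\quad\text{and}\quad L^d\|\Gamma^\Lambda(E)-\Gamma(E)\|\to0\quad\text{in probability.}
\]
\end{itemize}
The operator $K(E):=\su\,\Gamma(E)$ is then compact and self-adjoint. To each of its nonzero eigenvalues $\mu$ we attach the \emph{limit resonance} $t_\mu:=\omega_0-1/\mu$.
\begin{itemize}
\item[(A2)] Almost surely, the nonzero eigenvalues of $K(E)$ are simple.
\item[(A3)] Almost surely, every limit resonance at $E$ is a Lebesgue point of $\rho(\cdot,\omega)$.
\item[(A4)] Almost surely, no two of $E_1,\dots,E_r$ have a limit resonance in common.
\end{itemize}

Conditions (A1) and (A3) make the density of the return law converge in $L^1$. They correspond to the compactness condition in \cite{BT24}. Conditions (A2) and (A4) ensure that tuning a coupling creates only one eigenvalue. They correspond to the absence of short returns.

Let $f_\mu$ be a unit eigenvector of $K(E)$ for $\mu$, let $\varphi_\mu:=\Gamma(E)f_\mu/\|\Gamma(E)f_\mu\|$, and set
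\[
v(E,\omega):=\sum_{\mu:\,|t_\mu|\leq M}\rho(t_\mu,\omega)\,\frac{\|Qf_\mu\|^2}{\langle\varphi_\mu,B\varphi_\mu\rangle}.
\]
We shall see that the denominators are at least $\kappa$, so that $v\leq\rho_+\kappa^{-1}\rank Q$.

\begin{thm}\label{thm:sufficient}
Let $E_1,\dots,E_r$ satisfy \textup{(A)}. Then $(\xi_L^{E_1},\dots,\xi_L^{E_r})$ converges in law, for the vague topology, to a tuple of independent Poisson processes on $\R$ with constant intensities $\EE v(E_1,\cdot),\dots,\EE v(E_r,\cdot)$. Moreover $\EE\,\xi_L^{E_a}(A)\to|A|\,\EE v(E_a,\cdot)$ for every bounded interval $A$.
\end{thm}

\subsection{Simplicity and eigenvalue statistics for the continuum Anderson model}

The first theorem does not assume localization.

\begin{thm}\label{thm:simple}
Assume \textup{(H1)} and \textup{(H2)}. Almost surely, the following hold.
\begin{itemize}
\item[\textup{(i)}] For almost every $E\in\R$, the norm limit $K_\omega(E+i0)$ exists and its nonzero eigenvalues are simple.
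\item[\textup{(ii)}] The singular part of $H_\omega$ has spectral multiplicity at most one.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:poisson}
Assume \textup{(H1)} and \textup{(H2)}, and let $r\geq1$. For almost every $(E_1,\dots,E_r)\in\Sigma_{\mathrm{loc}}^r$, the tuple $(\xi_L^{E_1},\dots,\xi_L^{E_r})$ converges in law, as $L\to\infty$, to independent Poisson processes with intensities $n(E_1),\dots,n(E_r)$.
\end{thm}

Note that $n(E)>0$ for $\nu$-almost every $E$. The case $r=2$ gives a law of large numbers for the spacings.

\begin{cor}\label{cor:spacing}
Let $J\subset\Sigma_{\mathrm{loc}}$ be a bounded interval. For every $s>0$,
\[
L^{-d}\,\#\big\{k:\ \lambda_k^L\in J,\ L^d(\lambda_{k+1}^L-\lambda_k^L)>s\big\}\longrightarrow\int_Jn(E)\,e^{-sn(E)}\,\dd E\qquad\text{in probability.}
\]
\end{cor}

\section{Hitting and return laws for eigenvalues and the Poisson process}\label{sec:abstract}

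\subsection{The exact relation and its fixed point}

\begin{proof}[Proof (of Theorem \ref{thm:relation})]
By \eqref{eq:two} with $E=E'$, the projections $\Pi$ of distinct resonances have orthogonal ranges. Hence $\sum_t\tr(Q_j\Pi)\leq\rank Q$. Lemma \ref{lem:Q} gives $\tr BP\geq\kappa\tr P$, and the first claim follows.

Let $P_\lambda$ be the eigenprojections of $H_\omega^\Lambda$. By the definition of $B$,
\[
N=\sum_jY_j,\qquad Y_j:=\sum_{\lambda\in I}\frac{\tr P_\lambda}{\tr BP_\lambda}\,\tr\big(\suj\,Q_j\suj\,P_\lambda\big),
\]
where $\lambda$ runs over the distinct eigenvalues. Fix $j$ and all couplings except $\omega_j=t$. Let $\lambda_k(t)$ and $\varphi_k(t)$ be the analytic eigenvalues and eigenvectors given by (F3). Differentiating the eigenvalue equation shows that
\[
\langle\varphi_l,u_j\varphi_k\rangle=\lambda_k'(t)\,\delta_{kl}\qquad\text{whenever }\lambda_k(t)=\lambda_l(t).
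\]
Let $f_k$ be the vector $\suj\,\varphi_k$ normalized, or $0$ if that vector vanishes. The nonzero $f_k$ that belong to a given eigenvalue form an orthonormal basis of $\Ran\Pi$, and $\|Q_j\suj\,\varphi_k\|^2=\lambda_k'\|Q_jf_k\|^2$. Thus
\[
Y_j(\omega^{j,t})=\sum_k\one_I(\lambda_k(t))\,\frac{\tr P_{\lambda_k(t)}}{\tr BP_{\lambda_k(t)}}\,\|Q_jf_k(t)\|^2\,\lambda_k'(t).
\]
Each $\lambda_k$ is either constant or strictly increasing. Multiply by $\rho(t,T^j\omega)\,g(N(\omega^{j,t}))$, integrate in $t$, and substitute $E=\lambda_k(t)$ in each non-constant branch. This gives
\[
\EE\big[Y_j\,g(N)\,\big|\,(\omega_i)_{i\neq j}\big]=\int_I\sum_t\rho(t,T^j\omega)\,w_j(t,E)\,g\big(N(\omega^{j,t})\big)\,\dd E .
\]
Taking expectations and summing over $j$ proves \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop:fixed})]
The means are bounded, so the laws are tight. Any limit point $p$ satisfies $(k+1)p(k+1)=m\,p(k)$. Hence $p(k)=p(0)\,m^k/k!$, and $p(0)=e^{-m}$.
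\end{proof}

\subsection{Sufficient conditions for convergence to the Poisson process}

Let $E_1,\dots,E_r$ satisfy (A). For each $a$, let $A_a$ be a finite union of bounded open intervals with disjoint closures. Put
\[
E_a(\alpha):=E_a+\alpha L^{-d},\qquad I_L:=\bigcup_{a=1}^r\,(E_a+L^{-d}A_a),\qquad \bar v(\omega):=\sum_{a=1}^r|A_a|\,v(E_a,\omega).
\]
The union is disjoint for large $L$. We first evaluate one term of \eqref{eq:relation}.

\begin{lem}\label{lem:onesite}
Let $\Lambda=\Lambda(L)$ be admissible, let $N:=\tr\one_{I_L}(H_\omega^\Lambda)$, and let $g$ be bounded. Then
\[
D_L:=L^d\int_{I_L}\sum_t\rho(t,\omega)\,w_0(t,E)\,g\big(N(\omega^{0,t})\big)\,\dd E-\bar v(\omega)\,g\big(N(\omega)+1\big)
\]
tends to $0$ in $L^1(\PP)$.
\end{lem}

\begin{proof}[Proof (of Lemma \ref{lem:onesite})]
The first term of $D_L$ is bounded by Theorem \ref{thm:relation}, and Step 1 will show that $\bar v$ is bounded. It is therefore enough to find, in any subsequence, a further subsequence along which $D_L\to0$ almost surely.

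By (A1) and Fubini's theorem, we can choose it so that the following holds almost surely, for each $a$. The second limit in (A1) holds, and the first one holds for all $\alpha\in\partial A_a$ and for almost every $\alpha\in A_a$. Fix such an $\omega$, for which (A2)--(A4) also hold. There is then a sequence $\delta_L\to0$ such that the sets
\[
G_{a,L}:=\big\{\alpha\in\overline{A_a}\cup\{0\}:\ E_a(\alpha)\notin\operatorname{spec}H^\Lambda_\omega,\ \ \|\Gamma^\Lambda(E_a(\alpha))-\Gamma(E_a)\|\leq\delta_L\big\}
\]
contain $\partial A_a\cup\{0\}$ for large $L$, and $|A_a\setminus G_{a,L}|\to0$.

\smallskip
\emph{Step 1: the resonances in finite volume.} The limit resonances have no finite accumulation point, because the $K(E_a)$ are compact. Let $t_1,\dots,t_q$ be those that lie in $[-M,M]$, for all $r$ energies together. Write $E_{a(i)}$, $f_i$ and $\varphi_i$ for the energy and the vectors attached to $t_i$. The $t_i$ are distinct by (A2) and (A4), and they differ from $\omega_0$ by definition. Choose $\varepsilon\in(0,1)$ so that $W:=[-M-\varepsilon,M+\varepsilon]$ contains no other limit resonance.

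Suppose that $E\notin\operatorname{spec}H_\omega^\Lambda$. Then $t$ is a resonance of the site $0$ at $E$ exactly when $t=\omega_0-1/\mu$ for a nonzero eigenvalue $\mu$ of $K^\Lambda(E)$. The map $f\mapsto\Gamma^\Lambda(E)f$ is a bijection between the two eigenspaces. Now simple nonzero eigenvalues of compact self-adjoint operators, and their eigenvectors, are stable under small perturbations in norm. So for large $L$ and $\alpha\in G_{a,L}$, the resonances in $W$ at energy $E_a(\alpha)$ are numbers $t_i^L(\alpha)$, one for each $i$ with $a(i)=a$. Each has a one-dimensional eigenspace, spanned by a unit vector $\varphi_i^L(\alpha)$. With a suitable choice of phases, uniformly in $\alpha\in G_{a,L}$,
\begin{equation}\label{eq:conv}
t_i^L(\alpha)\to t_i,\qquad\varphi_i^L(\alpha)\to\varphi_i,\qquad w_0\big(t_i^L(\alpha),E_a(\alpha)\big)\to\frac{\|Qf_i\|^2}{\langle\varphi_i,B\varphi_i\rangle}.
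\end{equation}
Here $\langle\varphi_i,B\varphi_i\rangle\geq\kappa$, by Lemma \ref{lem:Q} and the second limit. The second part of (A1) gives in addition
\begin{equation}\label{eq:centre}
t_i^L(0)-t_i=o(L^{-d}).
\end{equation}

\smallskip
\emph{Step 2: monotonicity.} The vector $\su\,\varphi_i$ is a nonzero multiple of $f_i$, so $c_i:=\langle\varphi_i,u\varphi_i\rangle>0$. By \eqref{eq:two} and \eqref{eq:conv}, uniformly in $\alpha\neq\alpha'$ in $G_{a(i),L}$,
\begin{equation}\label{eq:slope}
L^d\,\frac{t_i^L(\alpha)-t_i^L(\alpha')}{\alpha-\alpha'}=\frac{\langle\varphi_i^L(\alpha),\varphi_i^L(\alpha')\rangle}{\langle\varphi_i^L(\alpha),u\,\varphi_i^L(\alpha')\rangle}\longrightarrow\frac1{c_i}.
\end{equation}
In particular $t_i^L$ is strictly increasing on $G_{a(i),L}$ for large $L$.

\smallskip
\emph{Step 3: tuning adds exactly one eigenvalue.} By (F1), the eigenvalues of $H^\Lambda_{\omega^{0,t}}$ increase strictly with $t$. So the number of eigenvalues below a given energy changes only when $t$ passes a resonance at that energy, and it then drops by the multiplicity. Apply this to the endpoints of $I_L$. For $t\in W$ that is not a resonance at one of these endpoints, we get
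\[
N(\omega^{0,t})=C_L+\sum_{i=1}^q\ \sum_{(\alpha',\alpha'')}\one\big\{t_i^L(\alpha')<t<t_i^L(\alpha'')\big\},
\]
where $(\alpha',\alpha'')$ runs over the components of $A_{a(i)}$ and $C_L$ does not depend on $t$. The intervals with index $i$ are disjoint by Step 2, and they shrink to $t_i$. For large $L$ none of the intervals contains $\omega_0$, so $C_L=N(\omega)$. If $\alpha\in A_{a(i)}\cap G_{a(i),L}$, exactly one of them contains $t_i^L(\alpha)$. Therefore
\begin{equation}\label{eq:plusone}
N\big(\omega^{0,t_i^L(\alpha)}\big)=N(\omega)+1 .
\end{equation}

\smallskip
\emph{Step 4: the density.} By \eqref{eq:centre} and \eqref{eq:slope}, $t_i^L$ maps $G_{a(i),L}$ into $[t_i-CL^{-d},t_i+CL^{-d}]$, and its inverse is Lipschitz with constant $2c_iL^d$. By (A3),
\begin{equation}\label{eq:leb}
\int_{G_{a(i),L}}\big|\rho(t_i^L(\alpha),\omega)-\rho(t_i,\omega)\big|\,\dd\alpha\leq2c_iL^d\int_{|t-t_i|\leq CL^{-d}}|\rho(t,\omega)-\rho(t_i,\omega)|\,\dd t\longrightarrow0 .
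\end{equation}

To conclude, write $L^d\int_{I_L}\dd E=\sum_a\int_{A_a}\dd\alpha$. The sets $A_a\setminus G_{a,L}$ contribute $o(1)$, since the integrand is bounded. On the remaining sets, \eqref{eq:conv}, \eqref{eq:plusone} and \eqref{eq:leb} give $D_L\to0$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:sufficient})]
Apply \eqref{eq:relation} to $N_L:=\tr\one_{I_L}(H_\omega^{\Lambda_L})=\sum_a\xi_L^{E_a}(A_a)$. Each site contributes $O(L^{-d})$. Let $S_L$ be the set of $j\in\Z^d$ such that $\Lambda_L$ contains the ball of radius $\sqrt L$ centred at $j$. The sites outside $S_L$ contribute $o(1)$ in total.

The term of a site $j\in S_L$ is the term of the site $0$ for the box $\Lambda_L-j$ and the configuration $T^j\omega$. Lemma \ref{lem:onesite} holds along every admissible sequence, so by stationarity it holds uniformly in $j\in S_L$. Hence
\[
\EE[N_L\,g(N_L)]=\EE\Big[\Big(L^{-d}\sum_{j\in S_L}\bar v(T^j\omega)\Big)\,g(N_L+1)\Big]+o(1).
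\]
By the mean ergodic theorem, the average in parentheses converges in $L^1$ to $m:=\EE\bar v$. Thus
\[
\EE[N_L\,g(N_L)]=m\,\EE\,g(N_L+1)+o(1).
\]
When $m>0$, this says that the return law and the hitting law agree in the limit. The choice $g=1$ gives $\EE N_L\to m$. The choice $g=\one_{\{k+1\}}$ and Proposition \ref{prop:fixed} then give $\PP(N_L=0)\to e^{-m}$.

View $(\xi_L^{E_a})_a$ as one point process on $\{1,\dots,r\}\times\R$. On finite unions of bounded intervals, its means and its avoidance probabilities converge to those of the announced Poisson process. Endpoints of the intervals do not matter, by Corollary \ref{cor:wegner}. Kallenberg's criterion \cite[Proposition 16.17]{Kal02} gives convergence in law. The restrictions of the limit to the $r$ lines are independent.
\end{proof}

\section{Simplicity and Poisson statistics for the continuum Anderson model}\label{sec:anderson}

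\subsection{The Birman--Schwinger operator below the spectrum}

Let $z_*:=-M\|U\|_\infty-1$. For real $z\leq z_*$ and $\omega\in[-M,M]^{\Z^d}$ we have $V_\omega-z\geq1$, so $K_\omega(z)\geq0$. Call a compact non-negative operator \emph{$\delta$-simple} if its eigenvalues in $[\delta,\infty)$ are simple.

\begin{lem}\label{lem:segment}
Let $W_0,W_1\geq1$ be bounded functions and $c:=\|W_1-W_0\|_\infty$. For $s\in[0,1]$ put
\[
G_s:=\big(-\Delta+(1-s)W_0+sW_1\big)^{-1},\qquad K_s:=\su\,G_s\su .
\]
If $\delta>0$ and $K_0$ is $\delta$-simple, then $K_s$ is $e^c\delta$-simple for all but finitely many $s\in[0,1]$.
\end{lem}

\begin{proof}[Proof (of Lemma \ref{lem:segment})]
We have $K_s'=-\su\,G_s(W_1-W_0)G_s\su$ and $G_s^2\leq G_s$. Hence $|\langle f,K_s'f\rangle|\leq c\langle f,K_sf\rangle$, and every analytic branch of positive eigenvalues satisfies $|\mu'|\leq c\mu$.

Suppose that the conclusion fails for infinitely many $s$. Along a subsequence, these parameters converge to some $s_*$, and their multiple eigenvalues converge to an eigenvalue of $K_{s_*}$ that is at least $e^c\delta$. By (F3), two of the local branches at $s_*$ agree at infinitely many points accumulating at $s_*$, so they coincide. We obtain an analytic function $\mu(s)$ near $s_*$ whose values are multiple eigenvalues.

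Continue $\mu$ to the left as far as this property persists, say to $s_0\geq0$. By the bound on $\mu'$, it has a limit at $s_0$. This limit is at least $\delta$ and is an eigenvalue of $K_{s_0}$. By (F3) at $s_0$, the function $\mu$ agrees with two of the local branches on a right neighbourhood of $s_0$. So it extends through $s_0$ with the same property. Therefore $s_0=0$ and $K_0$ has a multiple eigenvalue in $[\delta,\infty)$, a contradiction.
\end{proof}

The next lemma is the only place where the form of the free operator is used.

\begin{lem}\label{lem:split}
For all $z\leq z_*$ and $\delta>0$, there is a finitely supported $\omega\in(-M,M)^{\Z^d}$ such that $K_\omega(z)$ is $\delta$-simple.
\end{lem}

\begin{proof}[Proof (of Lemma \ref{lem:split})]
Let $\omega\in(-M,M)^{\Z^d}$ be finitely supported, let $G:=(H_\omega-z)^{-1}$, and let $\mu>0$ be a multiple eigenvalue of $K_\omega(z)$. We claim that for some $j$, the compression of
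\[
\partial_{\omega_j}K_\omega(z)=-\su\,G\,u_j\,G\su
\]
to the eigenspace of $\mu$ is not a multiple of the identity.

Assume the contrary. Take real orthonormal eigenvectors $f_1,f_2$ for $\mu$, and put $\psi_l:=G\su f_l$ and $\psi:=\psi_1+i\psi_2$. Then $\int u_j\psi_1^2=\int u_j\psi_2^2$ and $\int u_j\psi_1\psi_2=0$ for all $j$. That is,
\begin{equation}\label{eq:flat}
\int u_j\,\psi^2\,\dd x=0\qquad\text{for all }j\in\Z^d .
\end{equation}
Let $b:=\sqrt{-z}$. The function $h:=(-\Delta+b^2)\psi=\su(f_1+if_2)-V_\omega\psi$ has compact support. We have $\psi=\mathcal G*h$, where the free Green function satisfies $\mathcal G(x)\sim C|x|^{-(d-1)/2}e^{-b|x|}$ at infinity. For a unit vector $\theta$, let $F(\theta):=\int e^{b\theta\cdot y}h(y)\,\dd y$. As $|x|\to\infty$ with $x/|x|\to\theta$,
\begin{equation}\label{eq:far}
\frac{\psi(x+y)}{\mathcal G(x)}\longrightarrow e^{-b\theta\cdot y}F(\theta),\qquad\text{uniformly for bounded }y .
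\end{equation}
Every direction $\theta$ can be approached in this way by lattice points. So \eqref{eq:flat} gives
\[
F(\theta)^2\int u(y)\,e^{-2b\theta\cdot y}\,\dd y=0 .
\]
The integral is positive. Hence $F\equiv0$, and $\psi=o(\mathcal G)$ at infinity by \eqref{eq:far}.

Outside a ball containing the support of $h$, expand $\psi$ in spherical harmonics. A coefficient of degree $l$ is a decaying solution of the radial equation. It is therefore a multiple of $|x|^{1-d/2}\mathsf K_{l+d/2-1}(b|x|)$, where $\mathsf K$ is the Macdonald function. The ratio of this function to $\mathcal G$ has a positive limit at infinity, so the coefficient is zero. Thus $\psi$ has compact support. For $d=1$ the same conclusion holds, since $\psi$ is a multiple of $e^{-b|x|}$ near each of $\pm\infty$.

On the other hand $\su\,\psi=\mu(f_1+if_2)\neq0$, and so $(H_\omega-\mu^{-1}u-z)\psi=0$. This contradicts (F1), and the claim is proved.

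By first order perturbation theory, an arbitrarily small change of $\omega_j$ splits $\mu$ into at least two distinct eigenvalues. Now start from $\omega=0$, and let $k$ be the number of eigenvalues of $K_0(z)$ in $[\delta/2,\infty)$, counted with multiplicity. Whenever one of the $k$ largest eigenvalues is multiple, split it. Take the change so small that the strict inequalities among the $k+1$ largest eigenvalues persist, and that the $(k+1)$-th stays below $\delta$. After at most $k$ steps, the operator is $\delta$-simple.
\end{proof}

\begin{prop}\label{prop:below}
For each $z\leq z_*$, almost surely all nonzero eigenvalues of $K_\omega(z)$ are simple.
\end{prop}

\begin{proof}[Proof (of Proposition \ref{prop:below})]
Fix $\delta>0$. By Lemma \ref{lem:split}, choose $\omega^\circ$ such that $K_{\omega^\circ}(z)$ is $\delta/2$-simple. If $V_\omega=V_{\omega^\circ}$ on $\{|x|\leq R\}$, the resolvent identity gives
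\[
\|K_\omega(z)-K_{\omega^\circ}(z)\|\leq C\,\big\|\one_{\{|x|>R\}}(H_{\omega^\circ}-z)^{-1}\su\big\| .
\]
The right side tends to $0$ as $R\to\infty$, by compactness. So there is a finite set $S\subset\Z^d$ such that $K_\omega(z)$ is $\delta$-simple for every $\omega\in[-M,M]^{\Z^d}$ that agrees with $\omega^\circ$ on $S$.

Fix the couplings outside $S$, and let $c:=2M\|U\|_\infty$. By Lemma \ref{lem:segment}, each segment of $[-M,M]^S$ issued from $\omega^\circ|_S$ contains only finitely many points at which $K_\omega(z)$ fails to be $e^c\delta$-simple. These points form a closed subset of $[-M,M]^S$, and polar coordinates show that it has measure zero.

Given the couplings outside $S$, those in $S$ have a joint density bounded by $\rho_+^{\#S}$, as one sees by revealing them one at a time and using (H2). Hence $K_\omega(z)$ is almost surely $e^c\delta$-simple. Let $\delta\to0$ along a sequence.
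\end{proof}

\subsection{Proof of Theorem \ref{thm:simple}}

A holomorphic family of compact operators has no global discriminant, because its eigenvalues can run into $0$. The next proposition replaces it.

\begin{prop}\label{prop:continuation}
Let $z\mapsto K(z)$ be a holomorphic family of compact operators on a separable Hilbert space, defined on $\Omega:=\C\setminus[z_*+1,\infty)$. Suppose that the nonzero eigenvalues of $K(z)$ are simple for almost every $z\in[z_*-1,z_*]$. Suppose also that $K$ has a nontangential norm limit $K(E+i0)$ at almost every $E\in\R$. Then the nonzero eigenvalues of $K(E+i0)$ are simple for almost every $E$.
\end{prop}

\begin{proof}[Proof (of Proposition \ref{prop:continuation})]
\emph{Step 1: inside $\Omega$.} For a compact operator $A$, let $\mathsf m(A)$ be the largest modulus of a multiple nonzero eigenvalue, or $0$ if there is none. Set
\[
R(z):=\liminf_{z'\to z,\ z'\neq z}\mathsf m(K(z')),\qquad z\in\Omega .
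\]
Fix $z_0\in\Omega$, and a number $\delta>0$ that is not the modulus of an eigenvalue of $K(z_0)$. On a small disc $D$ around $z_0$, the eigenvalues of $K(z)$ of modulus larger than $\delta$ are the roots of a monic polynomial $P(z,\cdot)$ with holomorphic coefficients.

Let $P_1$ be the monic greatest common divisor of $P$ and its derivative, over the field of meromorphic functions on $D$. Its roots are roots of $P$, so its coefficients are locally bounded, hence holomorphic. For $z$ outside a discrete subset of $D$, the roots of $P_1(z,\cdot)$ are exactly the multiple roots of $P(z,\cdot)$. By continuity of the roots,
\begin{equation}\label{eq:roots}
\max\{R(z),\delta\}=\max\big(\{\delta\}\cup\{|\mu|:P_1(z,\mu)=0\}\big),\qquad z\in D .
\end{equation}
The right side is continuous. Its logarithm is subharmonic, by Vesentini's theorem on the spectral radius \cite[Section 6.4]{Ran95} applied to the companion matrix of $P_1$.

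Since $\delta$ can be taken arbitrarily small, $R$ is continuous, and $\log R$ is subharmonic near every point where $R>0$. Where $R=0$, the submean inequality is trivial. So $\log R$ is subharmonic on the connected set $\Omega$, or identically $-\infty$. By hypothesis, it equals $-\infty$ on $[z_*-1,z_*]$. A segment is not polar, so $R\equiv0$.

The roots of $P_1$ have modulus larger than $\delta$, so \eqref{eq:roots} now forces $P_1=1$. We conclude that, for all $z_0$ and $\delta$ as above, the discriminant of $P$ does not vanish identically near $z_0$.

\smallskip
\emph{Step 2: the boundary.} Suppose that the conclusion fails. Then $S:=\{E:\mathsf m(K(E+i0))>\delta_0\}$ has positive measure for some $\delta_0>0$. The space of compact operators is separable. So there is a compact operator $A$ such that each neighbourhood of $A$ contains $K(E+i0)$ for a set of $E\in S$ of positive measure.

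Choose $\delta\in(0,\delta_0)$ that is not the modulus of an eigenvalue of $A$. On a small open ball $\mathcal B$ around $A$, no eigenvalue has modulus $\delta$. The discriminant $\mathcal D$ of the eigenvalues of modulus larger than $\delta$ is then a bounded holomorphic function on $\mathcal B$.

By nontangential convergence, we can find $h>0$ and a compact set $S'\subset S$, of positive measure and of diameter less than $h$, such that $K(E+i0)\in\mathcal B$ for $E\in S'$ and $K(z)\in\mathcal B$ on
\[
\mathcal O:=\{x+iy:\ \operatorname{dist}(x,S')<y<h\}.
\]
This is a Jordan domain with rectifiable boundary. The function $\mathcal D\circ K$ is bounded and holomorphic on $\mathcal O$, and it tends to $0$ along the vertical at every point of $S'$. By the uniqueness theorem of Riesz and Privalov \cite[Chapters II and III]{Koo98}, it vanishes identically. This contradicts Step 1.
\end{proof}

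\begin{proof}[Proof (of Theorem \ref{thm:simple})]
(i) For every $E'$, the operator $\su\,\one_{(-\infty,E']}(H_\omega)$ is Hilbert--Schmidt, since the kernel of $e^{-H_\omega}$ has a Gaussian bound. The spectrum above $E'$ contributes to $K_\omega(z)$ a term that is holomorphic across $(-\infty,E')$. So by (F4), $K_\omega$ has nontangential norm limits almost everywhere. By Proposition \ref{prop:below} and Fubini's theorem, $K_\omega$ almost surely satisfies the other hypothesis of Proposition \ref{prop:continuation}. This proves (i).

\smallskip
(ii) Fix $\omega$ as in (i), and a Borel null set $Z$ that contains its exceptional energies. By (F5), for almost every $\tau$ the operator $H:=H_\omega+\tau u$ satisfies $\su\,\one_Z(H)=0$. We show that the singular part of such an $H$ is simple. This suffices, because $\omega^{0,t}$ has law $\PP$ when $t$ is drawn with density $\rho(\cdot,\omega)$.

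First, $\Ran\su$ is cyclic for $H$. Otherwise there is $\psi\neq0$, with bounded spectral support, such that $\su f(H)\psi=0$ for all bounded Borel $f$. The function $\Psi(x,y):=(\cosh(y\sqrt H)\psi)(x)$ solves $\Delta\Psi=(V_\omega+\tau u)\Psi$ on $\R^{d+1}$ and vanishes on an open set. This contradicts (F1).

Let $(e_k)$ be an orthonormal basis of $L^2(\R^d)$, and put
\[
\sigma_{kl}:=\langle\su\,e_k,\one_{(\cdot)}(H)\su\,e_l\rangle,\qquad\sigma:=\sum_k2^{-k}\sigma_{kk}.
\]
Then $\sigma(Z)=0$. By cyclicity, $\sigma$ is a maximal spectral measure, and the multiplicity at $\sigma$-almost every $E$ is the rank of the non-negative matrix $(\dd\sigma_{kl}/\dd\sigma)(E)$. By the differentiation theorems for Poisson integrals, two things hold for almost every $E$ with respect to the singular part of $\sigma$. The Poisson integral of $\sigma$ at $E+i\eta$ tends to infinity as $\eta\downarrow0$. The ratio of the Poisson integrals of $\sigma_{kl}$ and $\sigma$ tends to $(\dd\sigma_{kl}/\dd\sigma)(E)$.

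Suppose that the rank is at least $2$ at such a point $E\notin Z$. Then some principal $2\times2$ submatrix is positive definite. With $\widehat K(z):=\su(H-z)^{-1}\su$, it follows that
\begin{equation}\label{eq:plane}
\operatorname{Im}\langle f,\widehat K(E+i\eta)f\rangle\longrightarrow\infty,\quad\text{uniformly over the unit vectors $f$ of a fixed plane.}
\end{equation}

By the resolvent identity, $1+\tau K_\omega(z)$ is invertible for $\operatorname{Im}z>0$, and $\widehat K(z)(1+\tau K_\omega(z))=K_\omega(z)$. Since $E\notin Z$, the Fredholm operator $1+\tau K_\omega(E+i0)$ has a kernel of dimension at most one. It is bounded below on the orthogonal complement $X$ of this kernel. So is $1+\tau K_\omega(E+i\eta)$, uniformly for small $\eta$. Therefore $\widehat K(E+i\eta)$ is uniformly bounded on $(1+\tau K_\omega(E+i\eta))X$. This subspace has codimension at most one, so it contains a unit vector of the plane in \eqref{eq:plane}. This is a contradiction.
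\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}

Localization enters only through the following lemma.

\begin{lem}\label{lem:A1}
Let $J$ be a localization interval. Every $E\in J$ satisfies \textup{(A1)}. The operator $\Gamma(E)$ can be chosen jointly measurable in $(E,\omega)$, and $(H_\omega-E)\Gamma(E)=\su$ almost surely.
\end{lem}

\begin{proof}[Proof (of Lemma \ref{lem:A1})]
Call a family of random operators indexed by $k$ \emph{negligible} if, for every $p$ and all large $k$, its norm exceeds $\ell_k^{-p}$ with probability at most $\ell_k^{-p}$. This is required uniformly in $E\in J$ and in the boxes involved.

Choose smooth functions $0\leq\chi_k\leq1$, with uniformly bounded first and second derivatives, equal to $1$ on the centred cube of side $\ell_k-5/2$ and supported in the centred cube of side $\ell_k-3/2$. Put
\[
X_k(E):=\chi_k\,\Gamma^{\Lambda_{\ell_k}}(E),\qquad R_k(E):=[-\Delta,\chi_k]\,\Gamma^{\Lambda_{\ell_k}}(E).
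\]
For large $k$, functions in the range of $\Gamma^{\Lambda_{\ell_k}}(E)$ solve the homogeneous equation on $\Lambda_{\ell_k-1}\setminus\Lambda_{\ell_k-3}$. Caccioppoli's inequality and Definition \ref{def:loc} then show that $R_k(E)$ is negligible. Moreover
\begin{equation}\label{eq:gre}
(H-E)X_k(E)=\su+R_k(E),
\end{equation}
both for $H=H_\omega$ and for $H=H_\omega^\Lambda$ with $\Lambda\supset\Lambda_{\ell_k}$. If such a box has side at most $\ell_k^{16}$, Corollary \ref{cor:wegner} shows that
\begin{equation}\label{eq:negl}
X_k(E)-\Gamma^\Lambda(E)=(H^\Lambda_\omega-E)^{-1}R_k(E)\quad\text{is negligible.}
\end{equation}
Take $\Lambda=\Lambda_{\ell_{k+1}}$ and multiply by $\chi_{k+1}$. Since $\chi_{k+1}\chi_k=\chi_k$, the difference $X_k(E)-X_{k+1}(E)$ is negligible. By the Borel--Cantelli lemma, $X_k(E)$ converges almost surely in norm to a compact operator $\Gamma(E)$. Summing the bounds shows that $X_k(E)-\Gamma(E)$ is negligible. Since $H_\omega$ is closed, \eqref{eq:gre} gives $(H_\omega-E)\Gamma(E)=\su$.

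Let $\Lambda(L)$ be admissible, and let $k$ be the largest index with $\ell_k\leq L^{1/8}$. For large $L$ we have $L\leq\ell_k^{16}$ and $\Lambda(L)\supset\Lambda_{\ell_k}$. By \eqref{eq:negl}, $\Gamma^\Lambda(E)-\Gamma(E)$ is negligible, which gives the second limit in (A1).

For the first limit, let $E':=E+\alpha L^{-d}$, which lies in $J$ for large $L$. Then $\Gamma^\Lambda(E')-X_k(E')$ is negligible. By the resolvent identity and Corollary \ref{cor:wegner}, with probability at least $1-C/\ell_k$,
\[
\|X_k(E')-X_k(E)\|\leq C|\alpha|\,L^{-d}\,\ell_k^{2d+2}\leq C|\alpha|\,L^{-d/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:poisson})]
The set $\Sigma_{\mathrm{loc}}$ is a countable union of localization intervals. So we may let each $E_a$ range over one such interval, and take $E_+$ large. Lemma \ref{lem:A1} gives (A1). It also shows that, almost surely,
\begin{equation}\label{eq:true}
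H_{\omega^{0,t_\mu}}\,\varphi_\mu=E\,\varphi_\mu\qquad\text{for every limit resonance $t_\mu$ at $E$.}
\end{equation}
Indeed $(H_\omega-E)\Gamma(E)f_\mu=\su f_\mu=\mu^{-1}u\,\Gamma(E)f_\mu$. We now check the other conditions for almost every choice of the energies.

\smallskip
\emph{Condition \textup{(A2)}.} From $(H_\omega-E)\Gamma(E)=\su$ we get $\one_{\{E\}}(H_\omega)\su=0$, and hence $\su\,\one_{\{E\}}(H_\omega)=0$. By the spectral theorem,
\[
K_\omega(E+i\eta)=\su\,\frac{H_\omega-E}{H_\omega-E-i\eta}\,\Gamma(E)\longrightarrow\su\,\Gamma(E)=K(E)\qquad\text{strongly as }\eta\downarrow0 .
\]
So $K(E)=K_\omega(E+i0)$ whenever the latter exists. Theorem \ref{thm:simple}(i) and Fubini's theorem give (A2) for almost every $E$.

\smallskip
\emph{Condition \textup{(A3)}.} Fix $\omega$, and let $\mathcal T$ be the null set of points that are not Lebesgue points of $\rho(\cdot,\omega)$. Consider all triples $(t,E,\varphi)$ with $t\in\mathcal T$, $\|\varphi\|=1$ and $H_{\omega^{0,t}}\varphi=E\varphi$. By separability, they fall into countably many classes within each of which $|\langle\varphi,\varphi'\rangle|\geq1/2$. Within a class, \eqref{eq:two} gives $|E-E'|\leq2\|u\|_\infty|t-t'|$. So the energies of a class form a Lipschitz image of a subset of $\mathcal T$, which is a null set. By \eqref{eq:true} and Fubini's theorem, (A3) holds for almost every $E$.

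\smallskip
\emph{Condition \textup{(A4)}.} Fix $E_a$ and $\omega$. There are countably many limit resonances $t$ at $E_a$, and each $H_{\omega^{0,t}}$ has countably many eigenvalues. By \eqref{eq:true}, any other energy that shares a limit resonance with $E_a$ is one of these eigenvalues. Fubini's theorem gives (A4) for almost every tuple.

\smallskip
Theorem \ref{thm:sufficient} now applies, and it remains to identify the intensity. Let $J'$ be a subinterval of a localization interval. By Fubini's theorem and Corollary \ref{cor:wegner},
\[
\int_{J'}\EE\,\xi_L^E\big((0,1)\big)\,\dd E=L^{-d}\,\EE\tr\one_{J'}(H_\omega^{\Lambda_L})+O(L^{-d})\longrightarrow\int_{J'}n(E)\,\dd E .
\]
The integrand on the left is bounded, and it converges to $\EE v(E,\cdot)$ for almost every $E$. Since $J'$ is arbitrary, $\EE v(E,\cdot)=n(E)$ almost everywhere.
\end{proof}

\section{Eigenvalue statistics without a Minami estimate: a concluding perspective}\label{sec:perspective}

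Klein and Molchanov \cite{KM06} showed that a Minami estimate and localization together imply that the eigenvalues are simple. Our argument goes in the other direction, from a qualitative simplicity statement to the Poisson law. This is possible because the return law has a limit in infinite volume. A cluster is then an event for that limit, and one only has to show that it has probability zero.

Since the free Laplacian was used only in Lemma \ref{lem:split}, most periodic backgrounds can be added.

\begin{prop}\label{prop:periodic}
Let $V_0$ be real, bounded and $\Z^d$-periodic. For all $\gamma\in\R$ outside a countable set, Theorems \ref{thm:simple} and \ref{thm:poisson} hold for $H_\omega+\gamma V_0$.
\end{prop}

\begin{proof}[Proof (of Proposition \ref{prop:periodic})]
It suffices to treat $|\gamma|\leq\gamma_0$. Lower $z_*$ by $c:=\gamma_0\|V_0\|_\infty$. For each $k\geq1$, Lemma \ref{lem:split} gives a configuration for which the Birman--Schwinger operator at $\gamma=0$, $z=z_*$ is $1/k$-simple. Apply Lemma \ref{lem:segment} in the variable $\gamma$. For $\gamma$ outside a countable set and for all $k$, the operator at $(\gamma,z_*)$ is $e^c/k$-simple.

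Fix such a $\gamma$ and apply Lemma \ref{lem:segment} in the variable $z$. For $z\in[z_*-1,z_*]$ outside a countable set and for all $k$, the operator at $(\gamma,z)$ is $e^{c+1}/k$-simple. This is the conclusion of Lemma \ref{lem:split} for almost every $z\in[z_*-1,z_*]$, which is all that Proposition \ref{prop:continuation} requires. The other arguments use only that the background is bounded and periodic.
\end{proof}

Several questions are not settled here. We do not know whether the exceptional set in Proposition \ref{prop:periodic} is empty. Theorem \ref{thm:poisson} leaves out a null set of energies and gives no rate of convergence. If $\rho$ is continuous in $t$, then Theorem \ref{thm:sufficient} and Lemma \ref{lem:A1} show that only a failure of (A2) could prevent a Poisson limit at a given energy of $\Sigma_{\mathrm{loc}}$. Finally, the conditional density is essential to \eqref{eq:relation}, so the method does not apply to Bernoulli couplings.

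\appendix

\section{Additional proofs}

\subsection{Proof of Lemma \ref{lem:Q}}

Let $\varphi$ be a normalized eigenfunction as in the statement. The eigenvalue equation gives $\|\varphi\|^2_{H^1(\Lambda)}\leq C_1$, and (F2) gives $\langle\varphi,U\varphi\rangle\geq2\kappa$. The constants $C_1$ and $\kappa>0$ do not depend on $\Lambda$, $\omega$ or $\varphi$.

Let $\mathcal C$ be the finite family of open cubes of the grid $\frac12\Z^d$ that meet the support of $u$. By Rellich's compactness theorem, $\psi\mapsto\su\,\psi$ is compact from $\bigoplus_{D\in\mathcal C}H^1(D)$ to $L^2(\R^d)$. So for each $\varepsilon>0$ there is an orthogonal projection $Q$ of finite rank such that
\[
\|(1-Q)\su\,\psi\|^2\leq\varepsilon\sum_{D\in\mathcal C}\|\psi\|_{H^1(D)}^2 .
\]
Each cube of the grid lies either inside $\Lambda$ or outside it. We can therefore apply the translates of this inequality to $\varphi$ and add them up:
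\[
\langle\varphi,(U-B)\varphi\rangle=\sum_j\|(1-Q_j)\suj\,\varphi\|^2\leq\varepsilon\,C_1\,\#\mathcal C .
\]
It remains to choose $\varepsilon$ so that the right side is at most $\kappa$. \qed

\subsection{Proof of Corollary \ref{cor:spacing}}

Let $F_L(s)$ be the left side in the statement. For $0<s<s'$, put
\[
Y_L:=\big|\big\{E\in J:\ \xi_L^E((0,s])=0,\ \xi_L^E((0,s'])>0\big\}\big| .
\]
Theorem \ref{thm:poisson} with $r=1$ and dominated convergence give
\[
\EE Y_L\to y:=\int_J\big(e^{-sn(E)}-e^{-s'n(E)}\big)\,\dd E .
\]
The case $r=2$ gives $\EE Y_L^2\to y^2$. So $Y_L\to y$ in probability.

A gap $(\lambda_k^L,\lambda_{k+1}^L)$ contained in $J$ contributes $L^{-d}\int_s^{s'}\one\{L^d(\lambda^L_{k+1}-\lambda^L_k)>x\}\,\dd x$ to $Y_L$. The two ends of $J$ cause an error $O(L^{-d})$. Hence
\[
\int_s^{s'}F_L(x)\,\dd x\longrightarrow\int_s^{s'}\int_Jn(E)\,e^{-xn(E)}\,\dd E\,\dd x\qquad\text{in probability.}
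\]
The function $F_L$ is non-increasing, and the inner integral on the right is continuous in $x$. Bounding $F_L(s)$ by its averages over short intervals on either side of $s$ proves the corollary. \qed

\end{document}
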